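\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bT}{\mathbf T}
\newcommand{\bC}{\mathbf C}
\newcommand{\be}{\mathbf e}
\newcommand{\br}{\mathbf r}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\dr}{dr}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Non-critical Ising triangulations]{Non-critical Ising triangulations converge to the Brownian sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the scaling limit of random planar triangulations weighted by the partition function of the ferromagnetic Ising model, at every temperature except the critical one. With graph distances multiplied by a constant times $n^{-1/4}$, the triangulation with $2n$ faces converges to the Brownian sphere in the Gromov--Hausdorff--Prokhorov topology. The proof locates a giant Boltzmann map inside the triangulation and encodes it by a discrete snake with globally centered displacements. We show that the scaling limit of this snake survives conditioning on the total number of triangles. We then prove that distances in the Boltzmann map and in the triangulation are asymptotically proportional.
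\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study a random surface coupled to the Ising model. A \emph{triangulation} is a rooted planar map whose faces all have degree three; loops and multiple edges are allowed. For a triangulation $T$ and $\nu>0$, let
\[
Z(T,\nu)=\sum_{s:\,v(T)\to\{-,+\}}\nu^{\#\{\text{edges whose endpoints have the same spin}\}},
\]
and let $\bT_n$ be a triangulation with $2n$ faces, chosen with probability proportional to $Z(T,\nu)$. The model is ferromagnetic when $\nu>1$.

This model has a phase transition at $\nu_c=1+1/\sqrt7$. For $\nu\ne\nu_c$ there are positive constants $C_\nu,\lambda_\nu$ such that
\begin{equation}\label{eq:enum}
\sum_{T\text{ with }2n\text{ faces}}Z(T,\nu)\sim C_\nu\,\lambda_\nu^n\,n^{-5/2},
\end{equation}
whereas at $\nu_c$ the exponent is $7/3$; see \cite{BK,BBM,AMS}. Uniform triangulations also have exponent $5/2$. It has therefore been expected, since the work of Kazakov \cite{Kaz} and Boulatov and Kazakov \cite{BK}, that non-critical spins do not change the large-scale geometry of the surface. In modern terms, the prediction is that $\bT_n$ converges to the Brownian sphere. We prove it for all ferromagnetic parameters.

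\subsection{Main result}

Let $\be$ be a normalised Brownian excursion. Given $\be$, let $\br$ be the continuous centered Gaussian process with $\mathrm{cov}(\br_s,\br_t)=\min_{[s,t]}\be$ for $s\le t$. Let $D^*$ be the largest pseudo-metric on $[0,1]$ such that, for $s\le t$,
\[
D^*(s,t)\le \br_s+\br_t-2\max\Big(\min_{[s,t]}\br,\ \min_{[0,s]\cup[t,1]}\br\Big),
\]
and $D^*(s,t)=0$ whenever $\be_s=\be_t=\min_{[s,t]}\be$. The \emph{Brownian sphere} is the associated quotient metric space, equipped with the image of Lebesgue measure.

\begin{thm}\label{thm:main}
Let $\nu>1$ with $\nu\ne\nu_c$. Write $d_{\bT_n}$ for the graph distance and $\mathrm{m}_n$ for the uniform probability measure on $v(\bT_n)$. There is $\kappa=\kappa(\nu)\in(0,\infty)$ such that
\[
\big(v(\bT_n),\ \kappa\, n^{-1/4}d_{\bT_n},\ \mathrm{m}_n\big)
\]
converges in distribution to the Brownian sphere, in the Gromov--Hausdorff--Prokhorov topology.
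\end{thm}

By Kramers--Wannier duality, the theorem also covers the ferromagnetic model with spins on the faces, at all of its non-critical temperatures. We make no claim for $\nu=\nu_c$ or for $\nu<1$. The theorem is deduced from Propositions \ref{prop:cond}, \ref{prop:depth}, \ref{prop:phase}, \ref{prop:sphere} and \ref{prop:compare} at the start of Section \ref{sec:compare}.

\subsection{Related work}

The case $\nu=1$ is that of uniform triangulations, and is due to Le Gall \cite{LG}; quadrangulations were treated in \cite{LG} and by Miermont \cite{Mie13}. Addario-Berry and Albenque \cite{AA} obtained the same limit for regular critical Boltzmann maps, and Marzouk \cite{Mar} for bipartite maps with prescribed face degrees. Scaling limits have also been transferred between a map and its giant block, for example in \cite{AW} and recently by Stufler \cite{Stu}. A block is isometrically embedded in the map, which is not true of the submap that we use.

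For Ising triangulations, Albenque, M\'enard and Schaeffer \cite{AMS} constructed the local limit, and Chen and Turunen \cite{CT} studied interfaces in the half-plane. The closest earlier work is that of Albenque and M\'enard \cite{AM}. Using a gasket decomposition in the spirit of \cite{BBG}, they describe the spin cluster of the root as a Boltzmann map, which is regular critical when $\nu>\nu_c$. This determines the intrinsic geometry of a large cluster. It does not determine distances in the triangulation, where paths may leave the cluster. To our knowledge, no metric scaling limit for $\bT_n$ was known for any $\nu\neq1$.

Curien and Le Gall \cite{CLG} proved that certain local modifications of the metric of a uniform triangulation only multiply it by a constant; see also \cite{Car,Leh}. Their method relies on a skeleton decomposition specific to the model. We keep their idea of measuring the cost of crossing thin annuli, but need another way to produce the constant.

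\subsection{Overview of the proofs}

In Section \ref{sec:enc} we put the spins on the faces and delete some of the edges lying between two minus faces. The components of what remains, called \emph{clusters}, are Boltzmann maps with independently filled faces. The exact solution of the model shows that their face degrees have exponential tails on \emph{both} sides of the critical point. In Section \ref{sec:central} we reduce the study of $\bT_n$ to that of one giant cluster with small fillings.

The cluster is encoded by a branching random walk with unbounded offspring and dependent displacements, which are not individually centered. Moreover, this walk is conditioned on the total size of its heavy-tailed fillings. Here we use the main idea of Addario-Berry, Donderwinkel, Goldschmidt and Mitchell \cite{ADGM}. In a tree with $N$ nodes, the branches leading to a few random leaves contain only $O(\sqrt N)$ nodes. Up to a change of measure that tends to one, these form a size-biased sample from the list of all nodes. So only one size-biased displacement needs to be centered. Our conditioning depends on the tree only through that list, and in Section \ref{sec:snake} we deduce that it does not affect the scaling limit.

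Section \ref{sec:compare} compares the metrics of the cluster and of the triangulation. We let $\chi$ be the smallest cost per unit height at which an annulus can be crossed with non-vanishing probability along some sequence of scales. A lower bound follows from this definition. For the upper bound we plant cheap crossings along a geodesic at many scales. Planting at many scales is an idea from the work of Gwynne and Miller \cite{GM}, and the final covering argument is that of Katznelson and Weiss \cite{KW}.

\subsection{Asymptotic notation}

Positive constants $c,C$ may change from line to line, and may depend on $\nu$ and on other parameters that have been fixed. A quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$. An event holds \emph{with overwhelming probability} if its complement has negligible probability, and \emph{with high probability} if that probability tends to zero. The \emph{size} $|\cdot|$ of an object is the number of triangles it contains.

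\section{Clusters, trees, and their encodings}\label{sec:enc}

\subsection{Open edges and clusters}

Put $w=(\nu-1)/(\nu+1)\in(0,1)$. The condition $\nu\ne\nu_c$ reads $27w^2+2w\ne1$. Expand $Z(T,\nu)$ over even subgraphs, which are the interfaces of spin assignments on the faces. Up to a factor depending only on $n$, this gives $\sum_s w^{b(s)}$, where $s$ assigns spins to the \emph{faces} and $b(s)$ counts the edges with different spins on their two sides. From now on spins live on faces.

Given $\bT_n$, sample $s$ with probability proportional to $w^{b(s)}$. Declare each edge with equal spins on its two sides to be a \emph{bond} with probability $1-w$, and \emph{mark} each edge with probability $1-w$, all independently. An edge is \emph{closed} if it has spin $-$ on both sides and is a bond or is marked. Otherwise it is \emph{open}.

A triangulation with its spins and closed edges is a \emph{configuration}, and we write $\bC_n$ for the random configuration just defined. Its law is proportional to the following weight: a factor $g$ for each face, $1-w^2$ for each closed edge, and $w$ for each side of an open edge that lies in a minus face. By \eqref{eq:enum} we may fix $g=g_c$ so that the total weight $z_n$ of configurations of size $2n$ satisfies
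\begin{equation}\label{eq:zn}
z_n\asymp n^{-5/2}.
\end{equation}

A \emph{cluster} is a connected component of the subgraph formed by the open edges. It is a planar map, and each of its faces contains a \emph{filling}. A filling of perimeter $k$ is a triangulated rooted $k$-gon with at least one triangle, with spins and closed edges, whose boundary edges are open and whose other edges incident to the boundary are closed. Its weight is defined as above, counting only the inner side of each boundary edge. Conversely, filling the faces of any planar map gives a configuration in which that map is a cluster, and the weights multiply.

A \emph{disc} of perimeter $k$ is a rooted planar map whose root face has degree $k$ and whose other faces are filled. Let $Q_k$ and $F_k$ be the measures on fillings and on discs of perimeter $k$ given by these weights. Write $q_k$ and $f_k$ for their total masses, which are positive. Gluing a filling to a disc is a weight-preserving bijection onto the configurations rooted at an open edge. Consequently, for a function $\Phi\ge0$ of a filling and a disc,
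\begin{equation}\label{eq:count}
z_n\,\bE\Big[\sum_{\text{faces of clusters of }\bC_n}\Phi(\text{inside},\text{outside})\Big]\le 6n\sum_{k\ge1}(Q_k\otimes F_k)\big(\Phi;\ \text{total size }2n\big),
\end{equation}
provided that $\Phi$ does not depend on the position of the root on the common boundary.

Besides \eqref{eq:zn}, we need only one consequence of the exact solution. It is proved in the appendix.

\begin{prop}\label{prop:regular}
We have $\big(\limsup_k q_k^{1/k}\big)\big(\limsup_k f_k^{1/k}\big)<1$.
\end{prop}

A cluster of $\bC_n$ is \emph{central} if all its fillings have size at most $n$. Let $E^+$ be the event that a central cluster exists. Let $E^-$ be the event that one exists after all spins are reversed, with bonds and marks kept. Reversing the spins preserves the law.

\begin{lem}\label{lem:centroid}
There is at most one central cluster, and $E^+\cup E^-$ always occurs. In particular, $E^+$ has probability at least $1/2$ given $\bT_n$ and the bonds.
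\end{lem}

\begin{proof}
Each of two distinct clusters lies in a face of the other. These two faces cover the sphere and overlap, so one of them has size greater than $n$.

Group faces of equal spin into components, where faces sharing a vertex count as adjacent. The edges of a plus component are open, so it suffices to find a component, of either sign, none of whose complementary regions has size greater than $n$. Suppose there is none. Among all complementary regions of size greater than $n$, of all components, take a smallest one, $f$. Its boundary is connected, so the triangles inside $f$ along that boundary belong to a single component. Each complementary region of this component is either disjoint from $f$, and so has size less than $n$, or is strictly contained in $f$. This is a contradiction.
\end{proof}

\subsection{The slice encoding}

Consider finite plane trees whose nodes have type $\mathsf R$ or $\mathsf S$. An $\mathsf R$-node may be \emph{trivial}, in which case it has no children. Every other node carries a filling, of some perimeter $k$, and a sequence of $k-1$ steps in $\{-1,0,1\}$. The steps sum to $-1$ for type $\mathsf R$ and to $0$ for type $\mathsf S$. Each step $-1$ gives an $\mathsf R$-child and each step $0$ gives an $\mathsf S$-child. The weight of a tree is the product of the weights of its fillings.

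The root side of a filling is its \emph{base}, and its other sides correspond to the steps, in order. Let $t$ be a non-trivial tree with a root of type $\mathsf R$. Gluing the base of each non-trivial child to the corresponding side of its parent gives a triangulated polygon $P(t)$. We call its boundary vertices \emph{corners}, and number them $0,1,\dots$ from one end of the base to the other. Summing the steps gives labels $\Lambda(i)$, which go from $\Lambda(0)=0$ to $-1$ by increments $\pm1$. The falling sides correspond to the trivial nodes. The \emph{drop} of $t$ is $\dr(t)=-\min\Lambda$; the trivial tree has drop $1$.

Now view the boundary cyclically, and glue each rising side, including the base, to the next falling side at the same height. Two corners are then identified exactly when they have the same label and one of the two arcs between them contains no smaller label. This produces a configuration $T(t)$. The boundaries of the fillings form a cluster $G(t)$, rooted at the base. Let $o$ be the image of corner $0$, and let $v_*$ be the image of the corners of minimal label.

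The following is the bijection of Bouttier, Di Francesco and Guitter \cite{BDG}, in the slice form of Bouttier and Guitter \cite{BG}. The fillings are simply carried along by the faces.

\begin{thm}[\cite{BDG,BG}]\label{thm:slices}
The construction above is a weight-preserving bijection onto filled rooted planar maps with a marked vertex $v_*$, whose root edge leads from its origin $o$ to a vertex closer to $v_*$. The distance in $G(t)$ from a corner $i$ to $v_*$ is $\Lambda(i)+\dr(t)$.

Similarly, discs of perimeter $k$ with a marked vertex correspond to sequences of $k$ steps with sum $0$, carrying an $\mathsf R$-tree on each step $-1$ and an $\mathsf S$-tree on each step $0$. In both bijections the unmarked vertices correspond to the trivial nodes.
\end{thm}

We write $d_G$ and $d_T$ for the graph distances in $G(t)$ and $T(t)$, so that $d_T\le d_G$. Following the glued sides shows that if all labels on one of the arcs between corners $i$ and $j$ are at least $y$, then
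\begin{equation}\label{eq:arc}
d_G(i,j)\le\Lambda(i)+\Lambda(j)-2y.
\end{equation}
The corners of the subtree $t_v$ rooted at an $\mathsf R$-node $v$ form an interval. Such a corner is \emph{lateral} for $t_v$ if, within this interval, there is no smaller label before it or no smaller label after it. A corner that is not lateral can only be identified with others through arcs inside the interval. Hence \emph{a path in $T(t)$ can enter or leave $P(t_v)$ only at lateral corners}.

Let $R$ and $S$ be the total weights of the trees with root of each type. An $\mathsf R$-tree encodes a configuration with a marked vertex. An $\mathsf S$-tree becomes an $\mathsf R$-tree when attached to a triangle with steps $(0,-1)$. So \eqref{eq:zn} shows that $R$ and $S$ are finite, and that a tree of either type, drawn proportionally to its weight, satisfies
\begin{equation}\label{eq:treetail}
\bP\{\text{size}>x\}\le Cx^{-1/2}.
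\end{equation}
Such a tree is a two-type Bienaym\'e tree. Set $\gamma=S+2\sqrt R$.

\begin{lem}\label{lem:discs}
We have $c\gamma^kk^{-4}\le F_k(|\cdot|\le Ck^3)\le f_k\le\gamma^k$. Moreover, for some $\varepsilon>0$ and all $k,m\ge1$,
\begin{equation}\label{eq:Q}
\sum_jq_j\gamma^je^{\varepsilon j}<\infty\qquad\text{and}\qquad\gamma^kQ_k(|\cdot|=m)\le Ck^7m^{-5/2}.
\end{equation}
\end{lem}

\begin{proof}
The total weight of marked discs is $f_k^\bullet=[z^0](z+S+R/z)^k$. By the local limit theorem it lies between $c\gamma^kk^{-1/2}$ and $\gamma^k$. If $V$ is the number of vertices of the underlying map of a random marked disc, then
\begin{equation}\label{eq:unpoint}
F_k(\cA)=f_k^\bullet\,\bE[1/V;\cA].
\end{equation}
By \eqref{eq:treetail}, with probability at least $1/2$ each of its at most $k$ trees has size at most $Ck^2$. Then both the size and $V$ are at most $Ck^3$. This proves the first claim, and shows that $f_k^{1/k}\to\gamma$. The first bound in \eqref{eq:Q} now follows from Proposition \ref{prop:regular}. For the second, glue fillings of size $m$ to discs of size at most $Ck^3$, and apply \eqref{eq:zn}.
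\end{proof}

\subsection{A globally centered branching random walk}

As in \cite{Mie08}, we reduce to one type. A \emph{cell} consists of an $\mathsf R$-node together with all the $\mathsf S$-nodes that descend from it through $\mathsf S$-nodes only. The random $\mathsf R$-tree then becomes a one-type Bienaym\'e tree $\cT$ of independent cells. From now on, \emph{node} means a node of $\cT$. We write $N$ for the number of nodes, $V$ for the number of vertices of $G=G(\cT)$, and $T=T(\cT)$. The edges of $G$ whose endpoints have different labels correspond to the non-root nodes, so there are $N-1$ of them.

For a cell, let $\xi$ be its number of children, $\zeta$ its size, and $\pi$ the sum of the perimeters of its fillings. Write $\mu_0=\bP\{\xi=0\}$ for the probability that it is trivial. The label $\ell(v)$ of a node is the label of the first corner of $\cT_v$. Let $Y_1,\dots,Y_\xi$ be the differences between the labels of the children of a node and its own label. They are determined by the cell, and $|Y_j|\le\xi\le\pi$. Note that $\dr(\cT)=1-\min\ell$.

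\begin{lem}\label{lem:cell}
The variable $\pi$ has a finite exponential moment, $\bE[\zeta^p]<\infty$ for $p<3/2$, and $\bE[\xi]\le1$. Moreover,
\[
\bE\Big[\sum_{j\le\xi}Y_j\Big]=0,\qquad \beta^2:=\bE\Big[\sum_{j\le\xi}Y_j^2\Big]\in(0,\infty),\qquad\sigma^2:=\mathbf{Var}(\xi)\in(0,\infty).
\]
\end{lem}

\begin{proof}
In the two-type tree, the law of the filling at a node is at most $C\sum_k\gamma^kQ_k$. By \eqref{eq:Q}, its perimeter has an exponential moment, and its size exceeds $m$ with probability at most $m^{-3/2+o(1)}$. The mean matrix has positive entries and the tree is finite, so the Perron eigenvalue is at most $1$. Hence the branching process of $\mathsf S$-nodes alone is strictly subcritical. The moment bounds follow. Finiteness of $\cT$ gives $\bE[\xi]\le1$.

Replace each flat step in a cell, recursively, by the sequence of the corresponding child. This gives a sequence of steps $\pm1$ from $0$ to $-1$, and $Y_j$ is the height at which its $j$-th falling step starts. Reversing the order of the steps at every filling preserves the law and reverses this sequence. A falling step that started at height $y$ then starts at $-y$. This proves the centering. Finally, quadrangles with steps $(1,-1,-1)$ and $(-1,-1,1)$ have displacements $(1,0)$ and $(0,-1)$, so $\beta,\sigma>0$.
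\end{proof}

The same moment bounds hold for the component of $\mathsf S$-nodes at the root of an $\mathsf S$-tree, which we call an \emph{$\mathsf S$-cell}.

\section{The central cluster}\label{sec:central}

In this section we compare $\bT_n$ with $T(\cT)$ under the law
\[
\bP_n=\bP\{\,\cdot\mid\cG_n\},\qquad\cG_n=\{|\cT|=2n\text{ and every filling of $G$ has size at most }n^{5/6}\}.
\]

\subsection{Sizes of fillings}

\begin{lem}\label{lem:Ftail}
For each $p<3/2$ we have $F_k(|\cdot|\ge m)\le Ck^{3/2}\gamma^km^{-p}$.
\end{lem}

\begin{proof}
We may assume $p>1$, and we use \eqref{eq:unpoint}. By \eqref{eq:treetail}, the event $\{V\ge cm\}$ contributes at most $Ck^{3/2}m^{-3/2}$ to the expectation there.

A marked disc consists of at most $k$ independent $\mathsf S$-cells and a forest of cells. In depth-first order, the cells of the forest form an initial segment of an \textsc{iid} sequence. Cut that sequence into runs, each ending at a trivial cell. The forest consists of the first $V-1$ runs, and the sizes of the runs are \textsc{iid} with finite $p$-th moment. Take $c$ small and $j\le cm$. The inequalities of Minkowski and von Bahr--Esseen give
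\[
\bP\{V<2j,\ \text{size}\ge m\}\le C(k^p+j)m^{-p}.
\]
Divide by $j$ and sum over powers of two. The resulting factor $\log m$ is absorbed by changing $p$.
\end{proof}

\begin{lem}\label{lem:medium}
With high probability, no cluster of $\bC_n$ has a filling with size in $(n^{5/6},n]$. The expected number of edges in non-central clusters that have more than $n^{1/100}$ edges is $o(n)$.
\end{lem}

\begin{proof}
We apply \eqref{eq:count}. By Lemma \ref{lem:discs}, perimeters $k>\log^2n$ make a negligible contribution. For the first claim, \eqref{eq:Q} and Lemma \ref{lem:Ftail} bound the expected number of the remaining fillings by
\[
Cn^{7/2}\sum_{k\le\log^2n}\ \max_{m>n^{5/6}}Q_k(|\cdot|=m)\,F_k(|\cdot|\ge n)\le n^{7/2-25/12-3/2+o(1)}\to0.
\]
A non-central cluster has a filling of size greater than $n$. If the complementary disc has size $m$, the cluster has at most $(k+3m)/2$ edges. So the second expectation is, up to a negligible term, at most
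\[
Cn\sum_{k\le\log^2n}k^7\gamma^{-k}\sum_{m\ge n^{1/100}/2}m\,F_k(|\cdot|=m)\le n^{1-1/200+o(1)}.\qedhere
\]
\end{proof}

\subsection{Conditioning on the number of triangles}

Write $v_1,\dots,v_N$ for the nodes of $\cT$ in depth-first order, and put $\alpha=2/\bE[\zeta]$.

\begin{prop}\label{prop:cond}
We have $\bE[\xi]=1$ and $\bP\{\cG_n\}\asymp n^{-3/2}$. After forgetting roots, the total variation distance between the law of $T$ under $\bP_n$ and the law of $\bC_n$ given $E^+$ tends to zero.

Moreover, fix a function $\varphi$ of a cell. Under $\bP_n$, with overwhelming probability every cell has $\pi\le\log^2n$, and
\begin{equation}\label{eq:lln}
\max_{j\le N}\Big|\sum_{i\le j}\varphi(v_i)-j\,\bE[\varphi]\Big|\le
\begin{cases}n^{2/3}&\text{if }|\varphi|\le C(1+\pi)^3,\\ n^{9/10}&\text{if }|\varphi|\le C(1+\zeta).\end{cases}
\end{equation}
In particular, $N=\alpha n+O(n^{9/10})$ and $V=\mu_0\alpha n+O(n^{9/10})$.
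\end{prop}

\begin{proof}
Let $E'$ be the event that $\bC_n$ has a central cluster with at least two vertices and no filling larger than $n^{5/6}$. A cluster with one vertex is made of a filling of some perimeter $k$ and $k$ $\mathsf S$-cells. By \eqref{eq:Q} and Lemma \ref{lem:cell}, such clusters with at least $n^{1/6}$ faces have negligible weight. Together with Lemma \ref{lem:medium}, this gives $\bP\{E^+\setminus E'\}\to0$.

Let $\Psi$ be the number of choices of a marked vertex and a root edge of $G$ that are allowed in Theorem \ref{thm:slices}. On $\cG_n$ we have $1\le\Psi\le Cn^2$. Double counting shows that, for a function $\Phi$ of an unrooted configuration,
\begin{equation}\label{eq:double}
z_n\,\bE[\Phi(\bC_n);E']=6nR\,\bE[\Phi(T)/\Psi;\cG_n].
\end{equation}
By Lemma \ref{lem:centroid}, it follows that $\bP\{\cG_n\}\ge cn^{-7/2}$. On $\cG_n$ the tree has at least $n^{1/6}$ fillings, which would have negligible probability if $\bE[\xi]<1$. Thus $\bE[\xi]=1$.

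On $\cG_n$ the cells form an initial segment, of length at most $3n+1$, of an \textsc{iid} sequence. Negligible events remain negligible after conditioning on $\cG_n$. This gives the bound on $\pi$, and then Hoeffding's inequality gives the first case of \eqref{eq:lln}. In the second case we may truncate at $\zeta\le n^{5/6}\log^2n$. By Lemma \ref{lem:cell}, truncation changes the mean by $O(n^{-1/3})$ and leaves a variance $O(n^{1/2})$. Bernstein's inequality applies.

The at most $Cn^2$ trees encoding the same filled map are equally likely. So, with overwhelming probability, the estimate for $N$ holds for all of them at once. Since $\Psi$ is the sum of $N-1$ over the choices of $v_*$, we get $\Psi=(1+o(1))\mu_0\alpha^2n^2$ with overwhelming probability. The remaining claims follow from \eqref{eq:double}.
\end{proof}

\subsection{Depths of fillings}

The \emph{depth} of a filling is the largest distance from one of its vertices to its boundary. We control it by an induction on the size, modelled on those in \cite{HM,ADGM}.

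\begin{prop}\label{prop:depth}
Under $\bP_n$, with high probability every filling of $G$ has depth at most $n^{0.24}$.
\end{prop}

\begin{proof}
Fix $p\ge1$ and $\varepsilon=1/(4p)$. Given $N=j$, the height of $\cT$ exceeds $x$ with probability at most $Ce^{-cx^2/j}$ \cite{ADJ}. The expected number of nodes at height $h$ with $|\ell|>y$ is the probability that a random walk exceeds $y$ in modulus at time $h$. By Lemma \ref{lem:cell}, this walk is centered and has exponential moments. Using $h\le m^{1/2+\varepsilon}$ and $y=m^{1/4+\varepsilon}$, together with $\diam G\le4(1+\max|\ell|)$, we obtain
\[
\bE[(\diam G)^p;N\le2m]\le Cm^{p/4+1}.
\]

Let $A(m)$ be the sum, over configurations of size at most $m$, of the weight times the $p$-th power of the diameter. By Lemma \ref{lem:centroid}, we lose at most a factor $2$ by assuming that there is a central cluster. The diameter is then at most that of the cluster plus twice the largest depth of its fillings. By \eqref{eq:count},
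\[
A(m)-A(m/2)\le Cm^{p/4+2}+Cm\sum_kF_k(|\cdot|\ge m/4)\,Q_k(\mathrm{depth}^p;|\cdot|\le m/2).
\]
The terms with $k>\log^2m$ contribute $O(1)$. For the other terms and $m$ large, gluing to the small discs of Lemma \ref{lem:discs} gives
\begin{equation}\label{eq:QA}
\gamma^kQ_k(\mathrm{depth}^p;|\cdot|\le m/2)\le Ck^4A(m).
\end{equation}
By Lemma \ref{lem:Ftail}, these terms contribute at most $m^{-1/2+o(1)}A(m)$. Hence $A(m)\le2A(m/2)+Cm^{p/4+2}$ for large $m$, and so $A(m)\le Cm^{p/4+2}$.

Apply \eqref{eq:QA} with $m=2n^{5/6}$. The expected number of fillings in the first $3n+1$ cells with size at most $n^{5/6}$ and depth greater than $n^{0.24}$ is at most $Cn^{3+5p/24-0.24p}$. Since $5/24<0.24$ and $p$ is arbitrary, this is negligible.
\end{proof}

\subsection{The two phases}

It remains to remove the conditioning on $E^+$. We do not need to determine which of the two cases in the next proof occurs.

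\begin{prop}\label{prop:phase}
The total variation distance between the law of $\bT_n$ and its law given $E^+$ tends to zero.
\end{prop}

\begin{proof}
Let $\varphi$ be the sum of the spins in a cell, and $\Sigma$ the sum of all spins in $\bC_n$. By Proposition \ref{prop:cond} and symmetry, with high probability $\Sigma=\pm\alpha n\bE[\varphi]+O(n^{9/10})$ on $E^\pm$.

If $\bE[\varphi]\ne0$, then $\bP\{E^+\cap E^-\}\to0$. The claim follows from Lemma \ref{lem:centroid}, since $\bT_n$ has the same law given $E^+$ as given $E^-$.

Suppose instead that $\bE[\varphi]=0$, so that $\Sigma=O(n^{9/10})$ with high probability. Given $\bT_n$ and the bonds, the groups of faces joined by bonds receive independent uniform spins \cite{ES}. Reversing the largest group preserves the law, so with high probability every group has size $O(n^{9/10})$. Let $X$ be the number of edges in clusters that have more than $n^{1/100}$ edges. Opening or closing one edge changes $X$ by at most $2n^{1/100}+1$. The Efron--Stein inequality, applied to the spins of the groups and the marks, shows that with high probability
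\[
\mathbf{Var}(X\mid\bT_n,\text{bonds})\le Cn^{1/50}\,n\,n^{9/10}=o(n^2).
\]
On $E^+$ we have $X\ge cn$ with high probability, and $E^+$ has conditional probability at least $1/2$. Therefore $X\ge cn/2$ with high probability. By Lemma \ref{lem:medium}, this forces $\bP\{E^+\}\to1$.
\end{proof}

\section{Convergence of the snake and of the cluster}\label{sec:snake}

Let $H$ and $\ell$ denote the heights and labels of $v_1,\dots,v_N$, interpolated linearly. We use the following result, stated in our notation.

\begin{thm}[{\cite[Theorem 1.1]{ADGM}}]\label{thm:ADGM}
Consider a branching random walk with a critical aperiodic offspring distribution of variance $\sigma^2>0$ and finite third moment. Suppose that $\bE[\sum_jY_j]=0$, $\beta^2=\bE[\sum_jY_j^2]<\infty$ and $\bP\{\max_j|Y_j|>y\}=o(y^{-4})$. Then, conditionally on $N$ and as $N\to\infty$,
\begin{equation}\label{eq:snake}
\Big(\frac{H(Nt)}{\sqrt N},\frac{\ell(Nt)}{N^{1/4}}\Big)_{0\le t\le1}\ \xrightarrow{\ \mathrm d\ }\ \Big(\frac2\sigma\be_t,\ \beta\sqrt{\frac2\sigma}\,\br_t\Big)_{0\le t\le1}
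\end{equation}
for the uniform topology.
\end{thm}

This applies to $\cT$ by Lemma \ref{lem:cell} and Proposition \ref{prop:cond}. Recall also that $\bP\{N=j\}\sim cj^{-3/2}$. Put
\[
\bP'_n=\bP\{\,\cdot\mid n\le V\le2n\}.
\]
By concentration of the number of trivial cells, this conditioning event has probability of order $n^{-1/2}$, and differs from $\{n\le\mu_0N\le2n\}$ by an event of probability $o(n^{-1/2})$. Hence \eqref{eq:snake} holds under $\bP'_n$. So do the bound on $\pi$ and the first case of \eqref{eq:lln}, with the same proof. In contrast, $\bP_n$ fixes the exact value of a heavy-tailed sum, and needs a separate argument.

\begin{prop}\label{prop:snake}
The convergence \eqref{eq:snake} holds under $\bP_n$.
\end{prop}

The next two subsections contain the proof. The event $\cG_n$ depends only on the multiset of cells. Condition on this multiset and give the cells distinct names. Then $\cT$ is uniform among the plane trees that can be built from them.

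Broutin and Marckert \cite{BM} proved that the first coordinate of \eqref{eq:snake} converges for uniform trees with given degrees, provided that the empirical degree distribution converges to a critical law, its variance converges to the variance of that law, and the largest degree is $o(\sqrt N)$. These conditions hold by Proposition \ref{prop:cond}, so only the labels remain.

\subsection{Random finite-dimensional distributions}

We adapt the change of measure of \cite{ADGM}. Choose $k$ distinct uniform leaves. By \eqref{eq:lln}, their rescaled positions are asymptotically \textsc{iid} uniform. In the subtree that they span with the root, condition on the leaves, the branching cells and the children used at those cells, the plane shape, and the number of other cells on each segment. Let $m$ be the total number of these other cells. It is of order $\sqrt N$ in probability.

A \emph{slot} is a cell together with the index of one of its children. Let $W\sim N$ be the number of slots in the cells not yet fixed. The segments are described by a sequence of $m$ slots in distinct cells, with offspring numbers $\xi_1,\dots,\xi_m$, say. By the cycle lemma, the number of ways to complete the tree is proportional to the number of vacant slots, which is
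\[
s=\sum_{i\le m}(\xi_i-1)+O(\log^2n).
\]
Compare this with \emph{size-biased sampling}, in which one draws \textsc{iid} uniform slots and discards those whose cell has already appeared. The density of our sequence with respect to size-biased sampling is proportional to
\begin{equation}\label{eq:RN}
\frac sm\prod_{i\le m}\Big(1-\frac{\xi_1+\dots+\xi_{i-1}}W\Big).
\end{equation}

By \eqref{eq:lln}, the offspring number at a uniform slot has mean $1+\sigma^2+o(1)$ and bounded second moment. In particular, the number of discarded draws is tight. Thus $s/m\to\sigma^2$ in probability, and $s/m$ is bounded in $L^2$. The product in \eqref{eq:RN} is at most $1$, and differs from $\exp(-(1+\sigma^2)m^2/2N)$ by a quantity tending to zero in probability. It follows that the density tends to $1$ in $L^1$.

Again by \eqref{eq:lln}, and by global centering, the displacement at a uniform slot has mean $O(n^{-1/3})$ and variance $\beta^2+o(1)$. Its modulus is at most $\log^2n$. The drift over $m$ draws is therefore $o(N^{1/4})$, as are the contributions of the discarded draws and of the branching cells. By Lindeberg's theorem, the label increments along the segments are asymptotically independent centered Gaussians, with variance $\beta^2$ times the length of the segment.

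This proves \eqref{eq:snake} at the order statistics of $k$ independent uniform times, for every $k$. These distributions determine the law of a continuous process, so it remains to prove tightness.

\subsection{Tightness}

The following lemma transfers properties from the unconditioned tree to a large subtree of the conditioned one.

\begin{lem}\label{lem:fringe}
For all $\delta,\varepsilon>0$ there is $\theta>0$ with the following property. If $n$ is large and $\cA$ is a set of trees with $\bP\{\cT\in\cA\}\le\theta n^{-1/2}$, then with $\bP_n$-probability at least $1-\varepsilon$ some node $v$ has at least $(1-\delta)N$ descendants and satisfies $\cT_v\notin\cA$.
\end{lem}

\begin{proof}
Consider the ancestors of $v_{\lfloor N/2\rfloor}$ with height between $a\sqrt N$ and $2a\sqrt N$. Take $a$ small, and then $\delta'$ small. By the convergence of $H$ and \eqref{eq:lln}, with probability at least $1-\varepsilon/2$ these ancestors exist, and each has at least $(1-\delta)N$ descendants and $|\cT_v|\le(2-\delta')n$.

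Replacing $\cT_v$ by a trivial cell, and using \eqref{eq:zn}, we find that
\[
\bE\big[\#\{v:\cT_v\in\cA,\ |\cT_v|\le(2-\delta')n\};\cG_n\big]\le\frac{\bP\{\cT\in\cA\}}{\mu_0}\max_{m\ge\delta'n}\bE[V;|\cT|=m]\le C\theta n^{-1}.
\]
Under $\bP_n$ the expected number of such nodes is thus at most $C\theta\sqrt n$. Markov's inequality completes the proof.
\end{proof}

Fix $\varepsilon>0$. Let $\cA$ be the set of trees with between $\alpha n/2$ and $2\alpha n$ nodes in which two nodes at most $\varrho n$ apart in depth-first order have labels differing by more than $\varepsilon n^{1/4}$. By Theorem \ref{thm:ADGM}, Lemma \ref{lem:fringe} applies to $\cA$ when $\varrho$ is small. So the rescaled label process is asymptotically equicontinuous, in probability, on $[\delta,1-\delta]$ for every $\delta>0$.

For the endpoints, choose a uniform leaf $u$, and let $v$ be its ancestor at height $j=\lfloor a\sqrt N\rfloor$, if there is one. Let the \emph{top} be the tree obtained from $\cT$ by replacing $\cT_v$ with a marked leaf. Grafting the top onto $\cT_v$ at $u$ is a bijection on trees with a marked leaf of height at least $j$, and it preserves the multiset of cells. So the top has the same law as the subtree rooted $j$ generations above $u$.

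For small $a$, with probability close to one, the latter subtree occupies a short interval of time away from $0$ and $1$. Its rescaled labels therefore have small oscillation, and the same holds for the top. Finally, for $\delta$ small given $a$, the top contains the first and last $\delta N$ nodes with probability close to one. This gives tightness and completes the proof of Proposition \ref{prop:snake}. \qed

\subsection{From labels to distances}

Let $x_i$ be the vertex at the first corner of $\cT_{v_i}$, with $x_0=x_1$. The next proof is the re-rooting argument of Le Gall \cite{LG}.

\begin{prop}\label{prop:sphere}
Under $\bP_n$ and under $\bP'_n$, we have $N^{-1/4}d_G(x_{\lceil Ns\rceil},x_{\lceil Nt\rceil})\to\beta\sqrt{2/\sigma}\,D^*(s,t)$ in distribution, for the uniform topology on $[0,1]^2$.
\end{prop}

\begin{proof}
Falling sides correspond to trivial nodes. Hence \eqref{eq:arc} gives $d_G(x_i,x_j)\le\ell(v_i)+\ell(v_j)-2\min\ell+2$, where the minimum is over either cyclic interval between $i$ and $j$. The rescaled distances are therefore tight. Consider a joint subsequential limit with \eqref{eq:snake}, and write the limiting distance as $\beta\sqrt{2/\sigma}\,D$. Then $D$ is a continuous pseudo-metric satisfying the inequality in the definition of $D^*$.

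Suppose that $\be_s=\be_t$ and $\be>\be_s$ on $(s,t)$. There are nodes $v_i$, with last descendant $v_j$, such that $(i/N,j/N)\to(s,t)$. After the falling side of $v_j$, the boundary of $P(\cT_{v_i})$ only rises, so $d_G(x_i,x_j)\le\ell(v_i)-\ell(v_j)+2$. Since $\br_s=\br_t$, we get $D(s,t)=0$. The local minima of $\be$ are distinct, so this extends to all pairs with $\be_s=\be_t=\min_{[s,t]}\be$. Hence $D\le D^*$.

Given the unrooted filled map, the law of $v_*$ is proportional to the corresponding value of $N-1$. As in the proof of Proposition \ref{prop:cond}, with high probability all these values are $(1+o(1))V/\mu_0$. Thus $v_*$ is asymptotically uniform. Trivial nodes are evenly spread by \eqref{eq:lln}. So, for independent uniform $U$ and $U'$, the variable $D(U,U')$ has the law of $\br_U-\min\br$. This is also the law of $D^*(U,U')$ \cite{LG}. Therefore $D=D^*$.
\end{proof}

\begin{cor}\label{cor:balls}
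Fix $\varepsilon>0$. Under $\bP_n$ and under $\bP'_n$, the following statements about $(G,d_G)$ hold with probability tending to one as $n\to\infty$ and then $\delta\to0$.
\begin{enumerate}
\item[(a)] Every ball of radius $\varepsilon n^{1/4}$ contains at least $\delta n$ vertices.
\item[(b)] No ball of radius $\delta n^{1/4}$ separates two vertices at distance at least $\varepsilon n^{1/4}$ from its center.
\end{enumerate}
\end{cor}

\begin{proof}
Part (a) follows from the uniform continuity of $D^*$ and the even spread of trivial nodes. For (b), the Brownian sphere is homeomorphic to the sphere \cite{LGP}. So any two points are joined by a path avoiding a given third point. Such a path can be approximated by paths of $G$, and a compactness argument gives (b).
\end{proof}

\section{Comparing the two metrics}\label{sec:compare}

Throughout this section $L=n^{1/4}$. For a constant $\chi$ to be defined below, let
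\[
\Delta(t)=\max_{x,y\in v(G(t))}|d_T(x,y)-\chi\,d_G(x,y)|.
\]

\begin{prop}\label{prop:compare}
There is $\chi\in(0,1]$ such that $\Delta(\cT)/L\to0$ in probability, under $\bP'_n$ and under $\bP_n$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Proposition \ref{prop:compare}]
By Propositions \ref{prop:cond} and \ref{prop:phase}, we may work with $T$ under $\bP_n$. Assign to each trivial cell its vertex, and to every other cell the inner vertices of its fillings. This accounts for all vertices except $v_*$, which is adjacent to some $x_i$. By Proposition \ref{prop:depth} and the bound on $\pi$, with high probability every vertex assigned to $v_i$ is within distance $n^{0.24}+\log^2n=o(L)$ of $x_i$.

Match these vertices with the times in $[(i-1)/N,i/N]$. Match $x_i$ with the same times, and $v_*$ with the times of a neighbour. By Propositions \ref{prop:sphere} and \ref{prop:compare} and Skorokhod's representation theorem, we obtain a correspondence with the Brownian sphere whose distortion tends to zero when
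\[
\kappa^{-1}=\chi\beta(2/\sigma)^{1/2}\alpha^{1/4}.
\]
Apply \eqref{eq:lln} to the number of vertices assigned to a cell. It shows that the time $i/N$ of a uniform vertex can be coupled with a uniform point of $[0,1]$ so that their difference tends to zero. Gromov--Hausdorff--Prokhorov convergence follows.
\end{proof}

\subsection{Preliminary estimates}

\begin{lem}\label{lem:apriori}
Under $\bP'_n$, with high probability $d_G(x,y)\le C(d_T(x,y)+\log n)$ for all $x,y\in v(G)$.
\end{lem}

\begin{proof}
A path of $T$ between two vertices of $G$ yields a self-avoiding chain that alternates between incident vertices and faces of $G$. The number $j$ of faces is at most the length of the path. If they have degrees $k_1,\dots,k_j$, then $d_G(x,y)\le\sum k_i$.

Splitting the intermediate vertices along the chain merges these faces into one, and produces a disc of perimeter $\sum k_i$. The map can be recovered from the disc, the removed fillings, and the corner at which the chain leaves each face. So maps with such a chain, rooted at its start, have total weight at most $\prod_i(k_iq_{k_i}\gamma^{k_i})$. By \eqref{eq:Q}, the sum over degrees with $\sum k_i\ge s$ is at most $C^je^{-\varepsilon s/2}$. Take $s=C'(j+\log n)$ with $C'$ large, and sum over $j$. With overwhelming probability $G$ has $O(n)$ edges, so re-rooting, marking and conditioning cost only a power of $n$.
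\end{proof}

\begin{lem}\label{lem:drop}
For $a\ge1$ we have $ca^{-2}\le\bP\{\dr(\cT)>a,\ N\le Ca^4\}\le\bP\{\dr(\cT)>a\}\le Ca^{-2}$.
\end{lem}

\begin{proof}
The lower bound follows from Theorem \ref{thm:ADGM} for large $a$, and from a chain of quadrangles for bounded $a$.

For the upper bound, let $u(x)=1\wedge Ax^{-2}$ for $x>0$, and $u(x)=1$ for $x\le0$. For $x>\sqrt A$, a Taylor expansion, global centering and the exponential tails give $\bE[\sum_ju(x+Y_j)]\le Ax^{-2}+CAx^{-4}$. Hence, for $A$ large,
\begin{align*}
\bE\Big[1-\prod_{j\le\xi}(1-u(x+Y_j))\Big]&\le\bE\Big[\sum_ju(x+Y_j)\Big]-\bE[u(x+Y_1)u(x+Y_2);\xi\ge2]\\
&\le Ax^{-2}+(CA-cA^2)x^{-4}\le u(x).
\end{align*}
The left-hand side is trivially at most $u(x)$ for $x\le\sqrt A$. By induction on $h$, the probability that some node of height at most $h$ has label at most $-x$ is at most $u(x)$.
\end{proof}

For $k\ge1$, an \emph{exit node at level $k$} is a node of label at most $-k$ all of whose strict ancestors have labels greater than $-k$. Its \emph{overshoot} is $-k-\ell(v)$. Let $Z_k$ be the number of exit nodes. Criticality gives $\bE[Z_k]\le1$, and Lemma \ref{lem:drop} gives $\bP\{Z_k\ge1\}\le Ck^{-2}$.

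Replacing the subtrees at the exit nodes by trivial nodes gives the \emph{upper part} of the tree. Given the upper part, these subtrees are independent copies of $\cT$. A corner outside all of their intervals has label at least $-k$, or at least the label of the last corner of the preceding interval.

\begin{lem}\label{lem:overshoot}
For $1\le m\le\infty$, the expected number of nodes with overshoot greater than $M$ among the first $m$ exit nodes is at most $Ce^{-cM}\bE[Z_k\wedge m]$. The same holds for the last $m$ exit nodes.
\end{lem}

\begin{proof}
Explore the upper part in depth-first order, stopping at the $m$-th exit node. For $a\ge1$, let $e(a)$ be the expected number of explored nodes with label $a-k$. By Lemma \ref{lem:drop}, each time such a node is reached there is conditional probability at least $ca^{-2}$ of meeting an exit node within $Ca^4$ steps. Each exit node accounts for at most $Ca^4$ such occasions. Hence $e(a)\le Ca^6\,\bE[Z_k\wedge m]$.

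A child of such a node can have overshoot greater than $M$ only if $\xi>a+M$. The expectation in the statement is therefore at most $\sum_ae(a)\bE[\xi;\xi>a+M]$, which gives the bound. For the last exit nodes, explore from right to left.
\end{proof}

\subsection{Fans and the constant $\chi$}

Fix $\eta\in(0,1/4)$ and a vector $a=(a_1,\dots,a_m)$ of non-positive integers. For a large integer $r$, put $\rho=\lceil\eta r\rceil$. A \emph{fan} at scale $r$ is a sequence $(t_1,\dots,t_m)$ of independent copies of $\cT$, each conditioned on $\dr\ge\rho$, with the labels of $t_i$ shifted by $a_i$.

List the corners of $P(t_1),\dots,P(t_m)$ in order. Identify two corners with the same label $y$ and no smaller label between them, provided that they belong to the same tree or that $y\le-2\rho$. Call the resulting graph $K$. A \emph{gate} is a lateral corner of some $t_i$ with label greater than $-2\rho$. A \emph{descent} is a path in $K$ from a gate to a corner of label at most $-r$.

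\begin{dfn}\label{dfn:chi}
A number $b\ge0$ is \emph{attainable} if, for every $\eta\in(0,1/4)$, there is a vector $a$ such that
\[
\limsup_{r\to\infty}\bP\{\text{the fan has a descent of length at most }br\}>0.
\]
We let $\chi$ be the infimum of the attainable numbers.
\end{dfn}

Taking $a=(0)$ and following lateral corners shows, by Lemma \ref{lem:drop}, that $1$ is attainable. So $\chi\le1$.

\begin{lem}\label{lem:useful}
Let $b$ be attainable and $\eta\in(0,1/4)$. There are a vector $a$, an index $i\in\{0,\dots,m\}$, a constant $p>0$ and infinitely many $r$ such that, with probability at least $p$, the fan is \emph{useful} in the following sense. All its labels are at least $-r-2\rho$. It has a descent of length at most $br$, which starts either at a gate of $t_{i+1}$ with no smaller label before it in $t_{i+1}$, or at a gate of $t_i$ with no smaller label after it in $t_i$.
\end{lem}

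\begin{proof}
By the pigeonhole principle, the condition on the descent holds for some fixed $i$, with probability bounded below along a sequence of scales. Cut the trees at their first nodes of shifted label at most $-r$. A descent stopped at its first corner of label at most $-r$ uses no edge of the removed subtrees, since their lateral corners have labels at most $-r$. Identifications at higher labels do not depend on these subtrees either. So the existence of the descent is determined by the upper parts, and so is the conditioning $\dr\ge\rho$.

By Lemmas \ref{lem:drop} and \ref{lem:overshoot}, the expected number of removed subtrees is $O(\rho^2)$, and with high probability all overshoots are less than $\rho$. Given an upper part with these properties and at most $C\rho^2$ exit nodes, all removed subtrees have drop less than $\rho$ with probability bounded below, by Lemma \ref{lem:drop}.
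\end{proof}

\subsection{The upper bound}

\begin{prop}\label{prop:upper}
For every $\varepsilon>0$, with high probability under $\bP'_n$ we have $d_T(o,v_*)\le\chi\dr(\cT)+\varepsilon L$.
\end{prop}

\begin{proof}
Let $\Gamma_y$ be the vertex at the first corner with label $-y$. Then $(\Gamma_y,\ 0\le y\le\dr(\cT))$ is a geodesic of $G$ from $o$ to $v_*$. Fix an attainable $b\le1$, fix $\eta$, and take the data of Lemma \ref{lem:useful}. We shall choose an integer $M$, then $J$, and then scales $r_1<\dots<r_J$ from that lemma, none depending on $n$. Put $\rho_j=\lceil\eta r_j\rceil$ and $\rho_0=0$. Call a level $k$ \emph{good} if, for some $j\le J$,
\begin{equation}\label{eq:good}
d_T(\Gamma_k,\Gamma_{k+r_j+2\rho_j})\le br_j+6\rho_j.
\end{equation}

Fix $k\in[\varepsilon L,L/\varepsilon]$ and work under $\bP$. Condition on the upper part at level $k$, and suppose that $Z_k\ge2\rho_J^2$. The \emph{left} and \emph{right windows} of scale $j$ consist of the exit nodes with rank in $(\rho_{j-1}^2,\rho_j^2]$, counted from the start and from the end respectively. We take $\rho_j\ge2\rho_{j-1}$. Call scale $j$ \emph{regular} if at least half of the nodes in each of its windows have overshoot at most $M$.

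For each integer $y$, fix a finite tree with a marked leaf of label $y$; a chain of quadrangles will do. Grafting a tree at that leaf shifts its labels by $y$. Say that scale $j$ \emph{succeeds} if there is a useful fan $(t_1,\dots,t_m)$ at scale $r_j$ for which the following hold.
\begin{itemize}
\item Some $i$ nodes of the right window carry $t_1,\dots,t_i$ in order, and some $m-i$ nodes of the left window carry $t_{i+1},\dots,t_m$ in order. These nodes have overshoot at most $M$, and each $t_s$ is grafted on the fixed tree that gives its root the label $-k+a_s$.
\item Every other node of the two windows carries a tree of drop less than $\rho_j/2$.
\end{itemize}
At a regular scale there are at least $c\rho_j^{2m}$ choices of the $m$ nodes. When $r_1$ is large in terms of $M$, they give disjoint events. By Lemma \ref{lem:drop}, each has probability at least $c_M\,p\,\rho_j^{-2m}(1-C\rho_j^{-2})^{2\rho_j^2}$. So regular scales succeed independently, with probability at least some $p_M>0$ that does not depend on the scales.

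Suppose that scale $j$ succeeds, and also that, counting from either end,
\begin{equation}\label{eq:clean}
\begin{gathered}
\text{the exit nodes of rank at most $\rho_j^2$ have overshoot less than $\rho_j$, and}\\
\text{those of rank at most $\rho_{j-1}^2$ carry trees of drop less than $\rho_j$.}
\end{gathered}
\end{equation}
Consider the smallest cyclic arc that contains $t_1,\dots,t_i$, the base of $\cT$, and $t_{i+1},\dots,t_m$, in this order. Its corners outside the $t_s$ have labels greater than $-k-2\rho_j$. All identifications of the fan are therefore made in $T$, and its descent is a path of $T$. By \eqref{eq:arc} and the choice of $i$, this path starts within distance $4\rho_j$ of $\Gamma_k$. All labels on the arc are at least $-k-r_j-2\rho_j$. So, provided that $\dr(\cT)\ge k+r_j+2\rho_j$, the path ends within distance $2\rho_j$ of $\Gamma_{k+r_j+2\rho_j}$. Thus $k$ is good.

We now bound the ways in which this can fail. By Lemmas \ref{lem:drop} and \ref{lem:overshoot},
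\[
\bP\{Z_k<2\rho_J^2,\ \dr(\cT)\ge k+\varepsilon L\}=O(L^{-4}).
\]
By Lemma \ref{lem:overshoot}, a given scale is irregular with probability at most $Ce^{-cM}\bP\{Z_k\ge1\}$. By Markov's inequality, a bound of the same form holds for the event that more than half of the scales are irregular. The two lemmas also control the failure of \eqref{eq:clean}. Altogether, the probability that $\dr(\cT)\ge k+\varepsilon L$ and $k$ is not good is at most
\[
C(\varepsilon L)^{-2}\Big(e^{-cM}+(1-p_M)^{J/2}+\sum_{j\le J}\big(\rho_j^2e^{-c\rho_j}+\rho_{j-1}^2/\rho_j^2\big)\Big)+O(L^{-4}).
\]
The bracket can be made as small as we like by choosing $M$, then $J$, and then rapidly increasing scales. The event defining $\bP'_n$ has probability of order $L^{-2}$. So, with $\bP'_n$-probability as close to one as we like, at most $\varepsilon L$ of the levels $k\in[\varepsilon L,L/\varepsilon]$ with $k\le\dr(\cT)-\varepsilon L$ fail to be good.

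Follow $\Gamma$, taking the shortcut \eqref{eq:good} at each good level that we reach, and a single step otherwise. On $\{\dr(\cT)\le L/\varepsilon\}$ this gives
\[
d_T(o,v_*)\le(b+6\eta+6/r_1)\dr(\cT)+3\varepsilon L+O(1).
\]
The variable $\dr(\cT)/L$ is tight. Since $b-\chi$, $\eta$, $\varepsilon$ and $1/r_1$ can all be taken arbitrarily small, the proof is complete.
\end{proof}

Since $\dr(\cT)=d_G(o,v_*)$ is of order $L$, Proposition \ref{prop:upper} and Lemma \ref{lem:apriori} imply that $\chi>0$.

\subsection{The lower bound}

\begin{prop}\label{prop:lower}
For every $\varepsilon>0$, with high probability under $\bP'_n$ we have $d_T(o,v_*)\ge\chi\dr(\cT)-\varepsilon L$.
\end{prop}

\begin{proof}
Fix $b\in(0,\chi)$. Since $b$ is not attainable, there is $\eta$ such that, for every vector $a$, the probability of a descent of length at most $br$ tends to zero. Take $\delta<\varepsilon/4$, $r=\lfloor\delta L\rfloor$ and $\rho=\lceil\eta r\rceil$. We consider the boundedly many multiples $k$ of $r$ in $[\varepsilon L,L/\varepsilon]$.

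Let $t_1,\dots,t_m$ be the subtrees at the exit nodes of level $k$ that have drop at least $\rho$. By Lemmas \ref{lem:drop} and \ref{lem:overshoot}, with overwhelming probability all exit nodes have overshoot less than $\rho$. Moreover, under $\bP$, the expectation of $m$ is at most $C\rho^{-2}$, and the expected number of the $t_i$ with overshoot greater than $M$ is at most $C\rho^{-2}e^{-cM}$. So $m$ and these overshoots are tight under $\bP'_n$.

Under $\bP$, given $m\ge1$ and these overshoots, each cyclic rotation of $(t_1,\dots,t_m)$ is a fan, once $k$ is added to the labels. Since $\bP\{Z_k\ge1\}=O(L^{-2})$, we conclude that with high probability under $\bP'_n$,
\begin{equation}\label{eq:nodescent}
\text{for each $k$, no rotation of }(t_1,\dots,t_m)\text{ has a descent of length at most }br.
\end{equation}

Now let $k\le\dr(\cT)-\varepsilon L$. A \emph{$k$-gate} is a lateral corner of one of the $t_i$ with label greater than $-k-2\rho$. Call a vertex of $T$ \emph{$k$-inner} if it comes from a vertex of some $P(t_i)$ that is not a $k$-gate. Every corner with label at most $-k-2\rho$ lies in one of the $t_i$. Hence all edges at a $k$-inner vertex come from the polygons $P(t_i)$. The vertex $v_*$ is $k$-inner and $o$ is not. So every path from $o$ to $v_*$ visits a $k$-gate, and visits only $k$-inner vertices after the last one.

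Fix a geodesic of $T$ from $o$ to $v_*$. Let $\omega_k$ be its portion from the last $k$-gate to the next corner of label at most $-k-r$. A $k$-gate is not $(k+r)$-inner, since on one side of it in its tree all labels exceed $-k-r$. The last $(k+r)$-gate therefore comes later, and it has label at most $-k-r$. It follows that the paths $\omega_k$ are edge-disjoint.

Suppose that $\omega_k$ has length at most $br$. It passes between the polygons $P(t_i)$ using identifications at labels in $(-k-r,-k-2\rho]$, each made through an arc with no smaller label. If one of the $m$ cyclic gaps between consecutive trees is crossed by none of these arcs, then $\omega_k$ is a descent in the rotation that is cut at that gap. This contradicts \eqref{eq:nodescent}.

So every gap is crossed, and the first corner of each $t_i$ lies on one of the arcs. By \eqref{eq:arc}, all $k$-gates are then within $d_G$-distance $2r$ of $\omega_k$. By Lemma \ref{lem:apriori}, they all lie in a ball of $G$ of radius $C\delta L$ about the start of $\omega_k$. This ball separates $o$ from $v_*$, and by considering labels its center is at distance at least $\varepsilon L/2$ from both. By Corollary \ref{cor:balls}(b), such a ball exists with probability tending to zero as $n\to\infty$ and then $\delta\to0$.

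Outside this event every $\omega_k$ has length greater than $br$. On $\{\dr(\cT)\le L/\varepsilon\}$ we obtain $d_T(o,v_*)\ge b(\dr(\cT)-3\varepsilon L)$. Let $b\uparrow\chi$ and $\varepsilon\downarrow0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:compare}}

First consider $\bP'_n$. Given the unrooted filled map, the marked vertex and the root edge are uniform among the allowed choices, of which there are $O(n^2)$ with high probability. Suppose that $|d_T(x,y)-\chi d_G(x,y)|>\varepsilon L$. Since $d_T\le d_G$, the discrepancy exceeds $\varepsilon L/2$ for all pairs in the $d_G$-balls of radius $\varepsilon L/8$ about $x$ and $y$. Every vertex other than $v_*$ is the origin of an allowed root edge. By Corollary \ref{cor:balls}(a), the pair $(o,v_*)$ then falls in these balls with conditional probability bounded below. Propositions \ref{prop:upper} and \ref{prop:lower} thus give the claim under $\bP'_n$.

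Now consider $\bP_n$, and fix $\varepsilon>0$. Let $\cA$ be the set of trees with $V\in[\mu_0\alpha n/2,2\mu_0\alpha n]$ and $\Delta>\varepsilon L$. We have just shown that $\bP\{\cT\in\cA\}=o(n^{-1/2})$. By Lemma \ref{lem:fringe} and Proposition \ref{prop:snake}, with high probability there is a node $v$ such that $\Delta(\cT_v)\le\varepsilon L$, and all corners outside $\cT_v$ or lateral for it have labels at most $\varepsilon L$.

Suppose in addition that $\dr(\cT)\le\varepsilon L$. The corners just mentioned are then within $d_G$-distance $4\varepsilon L$ of one another. The lateral corners of $\cT_v$ have the same property in $G(\cT_v)$. In a path between two corners of $\cT_v$, we can replace the portion between its first and last lateral corners. This shows that distances between such corners in $T$ and in $T(\cT_v)$ differ by at most $4\varepsilon L$, and likewise for $G$ and $G(\cT_v)$. Every other vertex of $G$ is within $4\varepsilon L$ of a corner of $\cT_v$. Hence $\Delta(\cT)\le25\varepsilon L$, and we have shown that
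\[
\bP_n\{\Delta(\cT)>25\varepsilon L,\ \dr(\cT)\le\varepsilon L\}\to0.
\]
Finally, $\Delta(\cT)$ does not depend on the root or on the marked vertex. By Corollary \ref{cor:balls}(a), given the unrooted filled map, the conditional probability that $d_G(o,v_*)\le\varepsilon L$ is bounded away from zero in probability. Therefore $\bP_n\{\Delta(\cT)>25\varepsilon L\}\to0$. \qed

\appendix
\section{The exact solution: proof of Proposition \ref{prop:regular}}

In this appendix $g$ is a variable, so that $q_k$ and $f_k$ are power series in $g$ with non-negative coefficients. An edge next to a plus face is always open. Hence $f_k$ is the partition function of Ising triangulations with a boundary of length $k$, not necessarily simple, and a plus spin in the root face. The weights are $g$ per triangle and $w$ per edge separating different spins. Set
\[
f_0=1,\qquad W(x)=\sum_{k\ge0}f_kx^{-k-1},\qquad q(x)=\sum_{k\ge1}q_kx^{k-1},\qquad h=g(1-w^2).
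\]

We use the planar solution of the two-matrix model \cite{BK}, in the form proved in \cite[Chapter 8]{Eyn}. For our weights it reads as follows. Define formal series $u=1+O(g^2)$ and $r=\sqrt w\,h+O(g^3)$ by
\begin{equation}\label{eq:param}
r^2=\frac{w(1-u)(1+u-2w)}{8u},\qquad\tau:=g^2(1-w^2)^3=\frac{r^2(u^2-w^2+2r^2)}{w},
\end{equation}
and put
\[
x(z)=\frac1h\Big(rz+\frac{1-u}2+\frac{ru}{wz}-\frac{r^2}{wz^2}\Big).
\]
Then, as series in $g$ and $1/z$,
\begin{equation}\label{eq:curve}
(1-w^2)\,W(x(z))=x(z)-h\,x(z)^2-w\,x(1/z).
\end{equation}
The coefficients of $x(z)$ and the relations \eqref{eq:param} are those forced by $W(x)\sim1/x$.

\subsection{The range of the parameter}

From \eqref{eq:param} we have $(ur^2)'=w(w-u)/4$, where the prime denotes differentiation in $u$. It follows that
\[
\tau'(u)=-\frac{\big((u-w)^2-4r^2\big)\big(w(u+w)-4r^2\big)}{4uw}.
\]
On $[w,1]$ the function $r^2$ decreases to zero, while $\min\{(u-w)^2,w(u+w)\}$ increases from zero. So there is a unique $u_*\in(w,1)$ at which this minimum equals $4r^2$. We have $\tau'<0$ on $(u_*,1]$ and $\tau'(u_*)=0$. Let $g_*$ be the corresponding value of $g$. Then $u$ and $r$ are analytic in $g$ on $[0,g_*)$ and continuous at $g_*$. By \eqref{eq:curve}, the same holds for each $f_k$.

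Extracting a residue from \eqref{eq:curve} gives $\tau hf_1=\tau(1-u)/2-r^4u(u+w)/w^2$. Differentiating, we find
\[
\frac{d(\tau hf_1)}{d\tau}=\frac{1-u}2.
\]
The right-hand side has an infinite derivative at $g_*$, so $f_1$ is singular there. The generating function of configurations is $2gf_3$. Adding a pendant edge in the root face shows that $f_3\ge f_1$ coefficientwise. Hence $g_c\le g_*$, and by monotonicity it suffices to prove the proposition at $g_*$.

The critical points of $x(z)$ solve $wz^3-uz+2r=0$. This equation has three distinct real roots exactly when $u^3>27wr^2$. We have
\begin{align*}
u^3-\tfrac{27}4w(u-w)^2&=(u-3w)^2(u-\tfrac34w),\\
u^3-\tfrac{27}4w^2(u+w)&=(u-3w)(u+\tfrac32w)^2.
\end{align*}
Use the first identity when $u\le3w$ and the second when $u\ge3w$. They show that $u^3>27wr^2$ throughout $[u_*,1)$, unless $u=u_*=3w$. In that case $r^2=w^2$, and \eqref{eq:param} gives $27w^2+2w=1$, that is, $\nu=\nu_c$.

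So for $\nu\ne\nu_c$ and $0<g\le g_*$ there are two positive critical points $z_-<z_+$. The function $x(z)$ increases from $-\infty$ on $(0,z_-)$, decreases on $(z_-,z_+)$, and increases to $+\infty$ on $(z_+,\infty)$. Since $uz_\pm>2r$, both critical values are positive. Thus
\begin{equation}\label{eq:gap}
0<x(z_+)<x(z_-).
\end{equation}

\subsection{The weights of fillings}

Consider $z^2(x(z)-x)$ as a cubic in $z$ over the ring $\R[x][[g]]$. By Hensel's lemma it has a root $z_3\in g\,\R[x][[g]]$. The complementary quadratic factor has roots $z_1,z_2$, whose product is invertible in this ring. Here $z_1$ denotes the root that is large when $x$ is large.

Put $W_i=(x-hx^2-w\,x(1/z_i))/(1-w^2)$. Then $W_1=W$, and both $W_1+W_2$ and $W_1W_2$ belong to $\R[x][[g]]$. Removing the root edge of a disc gives Tutte's equation
\[
f_k=\sum_{l\ge1}q_lf_{k+l-2}+\sum_{i+j=k-2}f_if_j,\qquad k\ge1.
\]
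It says that $(x-q-W)W\in\R[x][[g]]$. Subtracting $W_1W_2$, we see that $(x-q-W_1-W_2)W$ also lies in this ring. At $g=0$ we have $W=(x-\sqrt{x^2-4})/2$, which is not rational. Looking at the lowest order in $g$ therefore shows that
\begin{equation}\label{eq:q}
q(x)=x-W_1-W_2.
\end{equation}

For $0<g\le g_*$, the root $z_3$ continues to the inverse of $x(z)$ on $(0,z_-)$. It is analytic in $(x,u)$ for $x<x(z_-)$. The right-hand side of \eqref{eq:q} is symmetric in $z_1$ and $z_2$, so it is analytic there too. In particular, each of its Taylor coefficients at $x=0$ is analytic in $g$ on $[0,g_*)$ and continuous at $g_*$. By Pringsheim's theorem and monotone convergence, the series $q_k$ and $f_k$ converge at $g_*$ to the values given by \eqref{eq:q} and \eqref{eq:curve}.

Now fix $g=g_*$. The function $q$ is analytic along $[0,x(z_-))$, and $W$ is analytic along $(x(z_+),\infty]$. Both have non-negative coefficients, so Pringsheim's theorem gives
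\[
\limsup_kq_k^{1/k}\le1/x(z_-)\qquad\text{and}\qquad\limsup_kf_k^{1/k}\le x(z_+).
\]
The proposition follows from \eqref{eq:gap}. \qed

\begin{thebibliography}{99}

\bibitem{AA} L. Addario-Berry and M. Albenque. Convergence of non-bipartite maps via symmetrization of labeled trees. \emph{Ann. H. Lebesgue} 4 (2021).

\bibitem{ADJ} L. Addario-Berry, L. Devroye and S. Janson. Sub-Gaussian tail bounds for the width and height of conditioned Galton--Watson trees. \emph{Ann. Probab.} 41 (2013).

\bibitem{ADGM} L. Addario-Berry, S. Donderwinkel, C. Goldschmidt and R. Mitchell. Discrete snakes with globally centered displacements. arXiv:2505.21823 (2025).

\bibitem{AW} L. Addario-Berry and Y. Wen. Joint convergence of random quadrangulations and their cores. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 53 (2017).

\bibitem{AM} M. Albenque and L. M\'enard. Geometric properties of spin clusters in random triangulations coupled with an Ising model. Preprint (2022).

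\bibitem{AMS} M. Albenque, L. M\'enard and G. Schaeffer. Local convergence of large random triangulations coupled with an Ising model. \emph{Trans. Amer. Math. Soc.} 374 (2021).

\bibitem{BBM} O. Bernardi and M. Bousquet-M\'elou. Counting colored planar maps: algebraicity results. \emph{J. Combin. Theory Ser. B} 101 (2011).

\bibitem{BBG} G. Borot, J. Bouttier and E. Guitter. A recursive approach to the $O(n)$ model on random maps via nested loops. \emph{J. Phys. A} 45 (2012).

\bibitem{BK} D. V. Boulatov and V. A. Kazakov. The Ising model on a random planar lattice: the structure of the phase transition and the exact critical exponents. \emph{Phys. Lett. B} 186 (1987).

\bibitem{BDG} J. Bouttier, P. Di Francesco and E. Guitter. Planar maps as labeled mobiles. \emph{Electron. J. Combin.} 11 (2004).

\bibitem{BG} J. Bouttier and E. Guitter. Planar maps and continued fractions. \emph{Comm. Math. Phys.} 309 (2012).

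\bibitem{BM} N. Broutin and J.-F. Marckert. Asymptotics of trees with a prescribed degree sequence and applications. \emph{Random Structures Algorithms} 44 (2014).

\bibitem{Car} A. Carrance. Convergence of Eulerian triangulations. \emph{Electron. J. Probab.} 26 (2021).

\bibitem{CT} L. Chen and J. Turunen. Ising model on random triangulations of the disk: phase transition. \emph{Comm. Math. Phys.} 397 (2023).

\bibitem{CLG} N. Curien and J.-F. Le Gall. First-passage percolation and local modifications of distances in random triangulations. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52 (2019).

\bibitem{ES} R. G. Edwards and A. D. Sokal. Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm. \emph{Phys. Rev. D} 38 (1988).

\bibitem{Eyn} B. Eynard. \emph{Counting Surfaces}. Birkh\"auser, 2016.

\bibitem{GM} E. Gwynne and J. Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223 (2021).

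\bibitem{HM} B. Haas and G. Miermont. Scaling limits of Markov branching trees with applications to Galton--Watson and random unordered trees. \emph{Ann. Probab.} 40 (2012).

\bibitem{KW} Y. Katznelson and B. Weiss. A simple proof of some ergodic theorems. \emph{Israel J. Math.} 42 (1982).

\bibitem{Kaz} V. A. Kazakov. Ising model on a dynamical planar random lattice: exact solution. \emph{Phys. Lett. A} 119 (1986).

\bibitem{LG} J.-F. Le Gall. Uniqueness and universality of the Brownian map. \emph{Ann. Probab.} 41 (2013).

\bibitem{LGP} J.-F. Le Gall and F. Paulin. Scaling limits of bipartite planar maps are homeomorphic to the 2-sphere. \emph{Geom. Funct. Anal.} 18 (2008).

\bibitem{Leh} T. Leh\'ericy. First-passage percolation in random planar maps and Tutte's bijection. \emph{Electron. J. Probab.} 27 (2022).

\bibitem{Mar} C. Marzouk. On scaling limits of random trees and maps with a prescribed degree sequence. \emph{Ann. H. Lebesgue} 5 (2022).

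\bibitem{Mie08} G. Miermont. Invariance principles for spatial multitype Galton--Watson trees. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 44 (2008).

\bibitem{Mie13} G. Miermont. The Brownian map is the scaling limit of uniform random plane quadrangulations. \emph{Acta Math.} 210 (2013).

\bibitem{Stu} B. Stufler. Non-bijective scaling limits and phase transitions of planar maps. arXiv:2608.21063 (2026).

\end{thebibliography}

\end{document}
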